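\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\NS}{NS}
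\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title[Kulikov models of generalized Kummer type]{Kulikov models for type II degenerations of generalized Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Kulikov models, that is, semistable models with trivial canonical bundle, for arbitrary type II degenerations of $2n$-dimensional hyperk\"ahler manifolds of generalized Kummer type. If $n+1$ is squarefree, we prove that such a model exists after a finite base change, and that its dual complex is PL-homeomorphic to the $n$-simplex. When the Picard number is maximal, we allow a birational modification of the generic fiber. The same holds for $K3^{[n]}$-type if $n-1$ is squarefree. Conversely, if $n+1$ is not squarefree, and is neither $8$ nor the square of a prime, we construct a type II degeneration of generalized Kummer type which has no Kulikov model after any base change and birational modification.
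\end{abstract}

\maketitle

\section{Introduction}

\subsection{Degenerations of surfaces}
Let $X$ be a projective family of manifolds with trivial canonical bundle over a punctured disc. A \emph{Kulikov model} of $X$ is a proper extension over the disc whose total space is smooth with trivial canonical bundle, and whose special fiber is a reduced strict normal crossings divisor. For K3 surfaces, such a model exists after a finite base change, by Kulikov \cite{Ku77} and Persson--Pinkham \cite{PP81}. It need not be projective.

\subsection{Hyperk\"ahler manifolds and their degenerations}
Now let the fibers $X_t$ be hyperk\"ahler manifolds of dimension $2n$, and let $N$ be the logarithm of the unipotent part of the monodromy on $H^2(X_t,\Z)$. The degeneration is of \emph{type II} if $N\neq0$ and $N^2=0$. In this case
$$J=\mathrm{Im}(N)\cap H^2(X_t,\Z)$$
is an isotropic lattice of rank two for the Beauville--Bogomolov form. It carries a limit Hodge structure of weight one.

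We use two numerical invariants. The \emph{divisibility} $d(X)$ is the index of the image of $H^2(X_t,\Z)\to\mathrm{Hom}(J,\Z)$. The Picard number $\rho(X)$ is that of a very general fiber. It is at most $b_2-4$, where $b_2=7$ for generalized Kummer type and $b_2=23$ for $K3^{[n]}$-type.

\subsection{Previous work on degenerations}
Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV18} studied minimal dlt models of hyperk\"ahler degenerations. These always exist after base change, but may be singular. Nagai \cite{Na08} constructed Kulikov models for Hilbert squares of type II degenerations of K3 surfaces. For more points, the constructions of \cite{GHHZ21} and \cite{ST25} are semistable as Deligne--Mumford stacks.

Halle, Hulek and Zhang \cite{HHZ26} constructed a degeneration of the generalized Kummer variety $\Kum^n(A)\subset\Hilb^{n+1}(A)$ from a type II degeneration $A$ of abelian surfaces. They proved that it is a projective Kulikov model in dimension two \cite[Thm.~1.2]{HHZ26}, and that its dual complex is PL-homeomorphic to a $2$-simplex in dimension four \cite[Thm.~1.3]{HHZ26}. They also observed that it is not semistable in dimension six. Kennedy-Hunt \cite{KH26} then built logarithmically smooth models of $\Kum^n(A)$, of types II and III and in all dimensions, and determined their dual complexes. His models are in general stacks. The essential skeleta of Hilbert schemes and generalized Kummer varieties had been computed by Brown and Mazzon \cite{BM19}.

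\subsection{Goal of this paper}
The explicit constructions above start from a family of surfaces, so they only reach divisors in the moduli spaces of polarized hyperk\"ahler manifolds. Our goal is to extend the two theorems of \cite{HHZ26} just quoted to higher dimensions and to the whole deformation class, with a manifold as total space, and to find out when this is impossible.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $X$ be a type II degeneration of hyperk\"ahler manifolds of dimension $2n\geq4$, of generalized Kummer type or of $K3^{[n]}$-type. Assume that $d(X)=1$. This is automatic if $n+1$, respectively $n-1$, is squarefree. Then the following holds after a finite base change.
\begin{enumerate}
\item If $\rho(X)<b_2-4$, then $X$ has a Kulikov model.
\item If $\rho(X)=b_2-4$, then $X$ is birational to a hyperk\"ahler degeneration with a projective Kulikov model.
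\end{enumerate}
In both cases the symplectic form extends to a nondegenerate relative logarithmic $2$-form, and the dual complex is PL-homeomorphic to the $n$-simplex.
\end{theorem}

In particular, the theorem applies to every type II degeneration of hyperk\"ahler fourfolds of known type, for instance of Fano varieties of lines on cubic fourfolds. In higher dimensions, the assumption on $d(X)$ cannot be removed.

\begin{theorem}\label{thm:counter}
Let $n+1=d^2k$ with $d,k\geq2$, and with $k\geq3$ if $d$ is even. There is a type II degeneration $X$ of generalized Kummer type and dimension $2n$ such that no degeneration birational to a finite base change of $X$ has a Kulikov model.
\end{theorem}

Taking $d$ prime, we obtain the following criterion.

\begin{cor}\label{cor:iff}
Let $n\geq2$, with $n+1$ neither $8$ nor the square of a prime. Then all type II degenerations of generalized Kummer type and dimension $2n$ have Kulikov models, up to base change and birational modification, if and only if $n+1$ is squarefree.
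\end{cor}

\subsubsection{Explicit models}
The proof of Theorem \ref{thm:main} has two parts. The first takes place in the setting of \cite{HHZ26}, but uses a different model.

\begin{theorem}\label{thm:kummer}
Let $A$ be a type II degeneration of abelian surfaces and let $n\geq1$. After a finite base change, $\Kum^n(A)$ has a projective Kulikov model.
\end{theorem}

We blow up the relative Hilbert scheme in determinantal ideals. The local model is the space of generalized isomorphisms of Gieseker \cite{Gi84} and Kausz \cite{Ka00}. Our use of it is modeled on the degenerations of moduli of Higgs bundles in \cite{BBN16,Da22}.

\subsubsection{Moving along the boundary}
The second part is the core of the paper. It shows, for any deformation type, that one Kulikov model produces all the others.

\begin{theorem}\label{thm:propagate}
Let $X$ and $X'$ be type II degenerations of hyperk\"ahler manifolds, and assume that $J^\perp/J$ has rank at least $3$ and contains a nonzero isotropic vector. Suppose that a parallel transport operator $H^2(X'_t,\Z)\to H^2(X_t,\Z)$ induces an isomorphism of Hodge structures $J'\to J$. If $X'$ has a projective Kulikov model $\cX'$, then statements (1) and (2) of Theorem \ref{thm:main} hold for $X$ after a finite base change. The resulting model carries a nondegenerate relative logarithmic $2$-form, and its dual complex is PL-homeomorphic to that of $\cX'$.
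\end{theorem}

The possible limit periods form a compact torus. We show that those realized by Kulikov models fill a monodromy invariant open set containing all torsion points, and that such a set is the whole torus. Openness follows the pattern of Friedman's work on K3 surfaces \cite{Fr84}. The torsion points are reached by a logarithmic variant of Namikawa's local triviality theorem \cite{Nam06}. The idea of exploiting the dynamics of the monodromy group is due to Verbitsky \cite{Ve15}.

\subsection{Open questions}
We do not know whether the birational modification in Theorem \ref{thm:main}(2) is ever necessary. We also leave open the values of $n$ excluded in Corollary \ref{cor:iff}, and the case $d(X)>1$ for $K3^{[n]}$-type. Degenerations of type III are not treated here.

\subsection{Structure of paper}
Section \ref{sec:prelim} contains background on periods. Theorem \ref{thm:kummer} is proved in Section \ref{sec:explicit}. Sections \ref{sec:deform} and \ref{sec:limit} treat deformations and limits of Kulikov models. Section \ref{sec:boundary} completes the proofs of Theorems \ref{thm:propagate} and \ref{thm:main}, and Section \ref{sec:counter} proves Theorem \ref{thm:counter}.

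\subsection{Convention}
We work over $\CC$. A \emph{degeneration} is a smooth projective variety over the field $K=\CC(\{t\})$ of convergent Laurent series, viewed also as a family over a small punctured disc $\Delta^*$. Models over $\Delta$ are required to be bimeromorphic to a projective model. Polydiscs are shrunk around the origin without mention.

\section{Preliminaries}\label{sec:prelim}

\subsection{Kulikov families}
Let $B=\Delta\times V$ be a polydisc with coordinates $(t,s)$. A \emph{Kulikov family} is a proper map $f\colon\cX\to B$ from a manifold with trivial canonical bundle, which is smooth over $t\neq0$, is given along $t=0$ in local coordinates by $(x,s)\mapsto(x_0\cdots x_k,s)$, and for which the components of $\{t=0\}$ are smooth. We write $\Omega^p_{\log}$ and $T_{\log}$ for the sheaves of relative logarithmic forms and vector fields.

We use the following case of the semistable reduction theorem \cite[Ch.~II, \S3 and Ch.~III]{KKMS}.

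\begin{lemma}\label{lem:KKMS}
Every finite base change of a Kulikov model has a projective toroidal resolution which is a Kulikov model. Its dual complex subdivides the original one. For a suitable base change, it can be chosen to refine any given rational projective subdivision.
\end{lemma}

The first assertion holds equally for the pullback of a Kulikov family along an arc, and over discrete valuation rings of residue characteristic zero.

\subsection{Marked hyperk\"ahler manifolds}
Let $\fM$ be a connected component of the moduli space of hyperk\"ahler manifolds marked by a lattice $L$. Its stabilizer $\Mon\subset O(L)$ has finite index \cite{Ve13}. We need three facts.
\begin{itemize}
\item[(T1)] The period map on $\fM$ is surjective. Two members with the same period are bimeromorphic and have the same positive cone. They are isomorphic if they share a K\"ahler class. See \cite{Ve13} and \cite[Thms.~1.3, 2.2]{Ma11}.
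\item[(T2)] There is a constant $c_0$ with the following property. Let $h\in L$ lie in the positive cone of a member of $\fM$, and suppose that no $(1,1)$-class $\beta\in L$ with $-c_0\leq\beta^2<0$ is orthogonal to $h$. Then $h$ is ample on a member with the same period. For $b_2\geq5$ this follows from \cite[Thm.~6.2]{AV15} and \cite[Thm.~3.17]{AV20}.
\item[(T3)] A class in the positive cone which is positive on all curves is K\"ahler \cite{Bou01}.
\end{itemize}
For $e$ isotropic and $a\perp e$, the Eichler transvection is the isometry
$$E(e,a)(x)=x+(x\cdot e)a-(x\cdot a)e-\tfrac12a^2(x\cdot e)e.$$
It is additive in $a$, so it lies in $\Mon$ when $a$ is sufficiently divisible.

\subsection{Periods of type II degenerations}
Fix a primitive isotropic lattice $J=\Z e_1\oplus\Z e_2\subset L$. Choose dual vectors $e_1^*,e_2^*\in L_\Q$ spanning an isotropic plane, and let $\Lambda_\Q\cong(J^\perp/J)_\Q$ be the orthogonal complement of these four vectors. It has signature $(1,b_2-5)$. Let $\Lambda$ be a multiple of the lattice $L\cap\Lambda_\Q$ such that $E(e_i,\lambda)\in\Mon$ for all $\lambda\in\Lambda$.

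\subsubsection{}
A period $\sigma$ with $\sigma\cdot e_1=1$ has the form
\begin{equation}\label{eq:period}
\sigma(\tau,z,w)=e_1^*+\tau e_2^*+z+we_2-(\tau w+\tfrac12z^2)e_1,\qquad z\in\Lambda_\CC,
\end{equation}
and then
\begin{equation}\label{eq:norm}
\sigma\cdot\bar\sigma=4\,\mathrm{Im}\,\tau\,\mathrm{Im}\,w+2(\mathrm{Im}\,z)^2.
\end{equation}
For $a\in J^\perp$, the number $a\cdot\sigma$ does not depend on $w$. The transvections $E(e_1,\lambda)$ and $E(e_2,\lambda)$ fix $\tau$, and send $(z,w)$ respectively to
\begin{equation}\label{eq:heis}
(z+\lambda,\,w)\qquad\text{and}\qquad(z+\tau\lambda,\,w-z\cdot\lambda-\tfrac12\tau\lambda^2).
\end{equation}

\subsubsection{}
Consider a marked type II degeneration with unipotent monodromy and isotropic lattice $J$. Then $N(x)=m\big((x\cdot e_1)e_2-(x\cdot e_2)e_1\big)$ with $m\in\Q$. By the nilpotent orbit theorem \cite{Sc73}, the functions
\begin{equation}\label{eq:w0}
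\tau,\qquad z,\qquad w_0=w-\frac{m}{2\pi i}\log t
\end{equation}
are holomorphic at $t=0$. Moreover $\tau(0)$ is the modulus of the Hodge structure on $J$. We order $e_1,e_2$ so that $\mathrm{Im}\,\tau(0)>0$, and then $m>0$ by \eqref{eq:norm}.

We call $(\tau_0,z_0)=(\tau(0),z(0))$ the \emph{limit point}. It is \emph{torsion} if $z_0\in\Lambda_\Q+\tau_0\Lambda_\Q$.

\begin{lemma}\label{lem:hodge}
Let $f\colon\cX\to B$ be a Kulikov family whose restriction to $s=0$ is a projective Kulikov model of such a degeneration. Then, near $0\in B$:
\begin{enumerate}
\item The sheaves $R^qf_*\Omega^p_{\log}$ are locally free and commute with base change.
\item The functions \eqref{eq:w0} are holomorphic on $B$, and $\sigma$ is the class of a nondegenerate section of $\Omega^2_{\log}$.
\item The restriction map $H^2(\cX,\Q)\to J^\perp_\Q$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
By Steenbrink \cite{St76}, the numbers $h^q(\Omega^p_{\log})$ are constant along $s=0$. The fibers near those over $\{s=0,\ t\neq0\}$ are K\"ahler with the same Hodge numbers. Thus the value at the origin is the generic value on $B$, and (1) follows by semicontinuity.

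The Hodge to de Rham spectral sequence degenerates generically, hence everywhere. The logarithmic de Rham cohomology is therefore locally free. Its connection has nilpotent residue \cite{St76}, so it is Deligne's canonical extension. In degree two it contains the line subbundle $f_*\Omega^2_{\log}$. A generator pairs nontrivially with $e_1$ at the origin, so we may take $\sigma$ as generator, and the functions \eqref{eq:w0} are among its coordinates in the standard frame of the canonical extension.

The injection $\mathrm{Sym}^nH^2\to H^{2n}$ of local systems makes one canonical extension a subbundle of the other. Hence $\sigma^n$ generates $f_*\omega_{\cX/B}$. As $\omega_{\cX/B}$ is trivial, $\sigma$ is nondegenerate. Finally, (3) is the local invariant cycle theorem for the slice $s=0$, since $H^2(\cX)=H^2(\cX_0)$.
\end{proof}

\section{Hilbert schemes and generalized Kummer varieties}\label{sec:explicit}

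Let $\cY\to\Delta$ be a projective Kulikov model of surfaces with bipartite special fiber. This means that $\cY_0=Y+Y'$, where the divisors $Y$ and $Y'$ are smooth but possibly disconnected.

The inclusion $\cO\to\cO(Y)$ induces a map between two tautological bundles of rank $r$ on $\Hilb^r(\cY/\Delta)$. Let $I_k$ be the ideal of its $k\times k$ minors. We define $\cH$ as the blowup in $I_1\cdots I_r$ of the closure of the locus $t\neq0$.

\begin{prop}\label{prop:hilb}
The space $\cH$ is a projective Kulikov model.
\end{prop}

\subsection{The local model}
Near a finite subset of $\cY_0$, we can identify $\cY$ with an open subset of $\CC^3$ so that $t=xy$ and $Y=\{x=0\}$. Distinct points are placed at distinct values of the third coordinate $z$. A generator of $\omega_{\cY/\Delta}$ is a unit times $\frac{dx}x\wedge dz$, and the induced volume forms on the Hilbert scheme differ by the norm of this unit.

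It therefore suffices to take $\cY=\CC^3$, to prove that $\cH$ is semistable, and to prove that the volume form $\Omega$ induced by $\frac{dx}x\wedge dz$ generates $\omega_{\cH/\CC}$.

\subsubsection{}
Put $G=GL_r$, with Lie algebra $\mathfrak g$. In the space of matrices satisfying $\sX\sY=\sY\sX=t$, take the closure of $\{t\neq0\}$. Let $\mathcal W$ be its blowup in the ideals $I_k$ of minors of $\sX$. The group $G\times G$ acts on $\mathcal W$.

Let $\mathcal W^\circ$ be the open set where each $I_k$ is generated by the leading principal minor. Its translates cover $\mathcal W$, because a general translate of a nonzero endomorphism of $\bigwedge^k\CC^r$ has nonzero leading entry. On $\mathcal W^\circ$, Gaussian elimination gives
$$\sX=u^-\,\mathrm{diag}(a_1,\dots,a_r)\,u^+,$$
where $u^\pm\in U^\pm$ are unipotent triangular matrices with regular entries. Since $I_k=(a_1\cdots a_k)$ and $\sY$ is regular, we have $a_1\mid\cdots\mid a_r\mid t$. Write
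$$a_i=t_0\cdots t_{i-1},\qquad t=t_0\cdots t_r.$$
Conversely, these formulas define a map $U^-\times\CC^{r+1}\times U^+\to\mathcal W^\circ$, which is thus an isomorphism. So $\mathcal W$ is semistable. The divisors $\{t_i=0\}$ are defined globally in terms of the ideals $I_k$.

\subsubsection{}
Over $t\neq0$, the pairs $(\sZ_1,\sZ_2)$ with $\sZ_1\sX=\sX\sZ_2$ form a subbundle of $\mathfrak g\oplus\mathfrak g$. For $\sX$ diagonal, its equations are
\begin{equation}\label{eq:S}
(\sZ_2)_{ij}=\frac{a_j}{a_i}(\sZ_1)_{ij}\quad(i\leq j),\qquad(\sZ_1)_{ij}=\frac{a_i}{a_j}(\sZ_2)_{ij}\quad(i>j).
\end{equation}
Hence it extends to a $G\times G$-equivariant subbundle $\mathcal S$ over $\mathcal W$. By continuity, $\mathcal S$ is its own orthogonal complement for the form $\tr(\sZ_1\sZ_1')-\tr(\sZ_2\sZ_2')$, and its points satisfy $\sZ_1\sX=\sX\sZ_2$ and $\sY\sZ_1=\sZ_2\sY$.

Let $\mathcal R\subset\mathcal S\times\CC^r\times(\CC^r)^*$ be the open set where the vector $v\in\CC^r$ generates $\CC^r$ under $\sX,\sY,\sZ_1,\sZ_2$. Writing $v^*$ for the covector, define
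$$\mu\colon\mathcal R\to\mathfrak g,\qquad\mu=\sZ_1-\sZ_2+vv^*.$$

\begin{lemma}\label{lem:moment}
The map $\mu$ is a submersion on every stratum of $(\mathcal R,\{t=0\})$.
\end{lemma}

\begin{proof}
Let $\xi\in\mathfrak g$ be orthogonal to the image of the tangent space of the stratum. Varying $(\sZ_1,\sZ_2)$ in a fiber of $\mathcal S$ shows that $(\xi,\xi)$ lies in this fiber. So $\xi$ commutes with $\sX$ and $\sY$. Moving the point of $\mathcal S$ by $G\times G$ shows that $\xi$ commutes with $\sZ_1$ and $\sZ_2$. Varying $v^*$ gives $\xi v=0$. Since $v$ generates $\CC^r$, we get $\xi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hilb}]
By Lemma \ref{lem:moment}, $\mu^{-1}(0)$ is semistable. In particular, the locus $t\neq0$ is dense in it. On this locus, $[\sX,\sZ_2]+v(v^*\sX)=0$ and $v$ is cyclic for $\sX,\sZ_2$. This forces $v^*=0$ by \cite[Prop.~2.8]{Nak99}. So on all of $\mu^{-1}(0)$ we have $v^*=0$, and $\sZ_1=\sZ_2$ commutes with $\sX$ and $\sY$. Commuting triples with a cyclic vector form the tautological frame bundle over the Hilbert scheme. Hence $\mu^{-1}(0)$ is the frame bundle over $\cH$, and $\cH$ is semistable.

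Consider the invariant relative form $\det(\sX)^{-r}d\sX\,d\sZ_2\,dv\,dv^*$ on $\mathcal R$. On $\mathcal W^\circ$,
$$\det(\sX)^{-r}d\sX=\pm\prod_{i<j}\frac{a_i}{a_j}\cdot du^-\,du^+\prod_i\frac{da_i}{a_i}.$$
By \eqref{eq:S}, $d\sZ_2$ is $\prod_{i<j}(a_j/a_i)$ times a generator of $\det\mathcal S^*$. So our form generates $\omega_{\mathcal R/\CC}$. By adjunction and descent, it yields a generator $\Omega'$ of $\omega_{\cH/\CC}$.

The ratio $\Omega/\Omega'$ is a unit on $\Hilb^r(\CC^*\times\CC)\times\CC^*$, so it equals $c\,t^a\det(\sX)^b$. The relative Hilbert schemes of $\{x\neq0\}$ and $\{y\neq0\}$ are open in $\cH$, and $\Omega$ is a generator on both. On the first $\det\sX$ is a unit, and on the second it is $t^r$ times a unit. Hence $a=b=0$.
\end{proof}

\subsection{The Kummer locus}

\begin{proof}[Proof of Theorem \ref{thm:kummer}]
Let $T=(\CC^*)^2$, with coordinates $(z,u)$. After base change,
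$$A_t=T/\langle(a,b),(c,t^M)\rangle,$$
where $a,b,c$ are units on $\Delta$, $|a|<1$ and $M$ is even. Mumford's construction gives a projective Kulikov model $\cY$ with a $T$-action, whose special fiber is a cycle of $M$ surfaces (see \cite[\S3]{HHZ26}). It has local coordinates $(z,\,u/t^k,\,t^{k+1}/u)$. We form $\cH$ with $r=n+1$. The action of $T$ lifts to $\cH$.

Near a point of $\cH_0$, choose such coordinates at each point of the support, and let $\zeta$ and $\upsilon$ be the norms of $z$ and $u$. Then $(\zeta,\upsilon)$ represents the summation map. The function $\zeta$ is a unit. The function $\upsilon$ is meromorphic with divisor supported on $\cH_0$, and is well defined up to units and powers of $t^M$.

Thus $\ord\upsilon$ is an affine function on each simplex of the dual complex, defined modulo $M\Z$. We cut the simplices along $\ord\upsilon\in M\Z$. This subdivision is projective. Indeed, let $\psi$ be a convex piecewise linear function on $\R$ whose slope jumps by one at each point of $M\Z$. On each simplex, subtract from $\psi(\ord\upsilon)$ the affine function with the same values at the vertices. The results are well defined, glue, and bend exactly along the cuts.

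By Lemma \ref{lem:KKMS}, after base change we obtain a projective Kulikov model $\cH'$ refining this subdivision. The action of $T$ lifts to $\cH'$ and preserves its strata. We keep writing $t$ for the old parameter. Near a point $p\in\cH'_0$, and for every $j$, one of the functions $(\upsilon t^{-Mj})^{\pm1}$ is holomorphic. So
$$g_{ij}=(\zeta a^{-i}c^{-j},\ \upsilon b^{-i}t^{-Mj})$$
is a holomorphic map to $\CC^*\times\PP^1$.

Near $p$, the variety $\Kum^n(A)$ is the union of the loci $g_{ij}=(1,1)$. Only finitely many of them are nonempty, because $\log|\zeta|$ and $\log|\upsilon|/\log|t|$ are bounded. At most one contains $p$. If it does, then the corresponding $g=g_{ij}$ maps a neighborhood of $p$ to $T$, and $g(\lambda x)=\lambda^{n+1}g(x)$ for $\lambda\in T$ near the identity. Therefore $g$ is a submersion on each stratum.

It follows that the closure of $\Kum^n(A)$ is a submanifold of $\cH'$ transverse to all strata. The two vector fields generating the $T$-action trivialize its normal bundle. By adjunction, it is a Kulikov model.
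\end{proof}

\section{Deformations of Kulikov models}\label{sec:deform}

\begin{definition}\label{def:chart}
A \emph{chart} consists of an open polydisc $V$ in the space of pairs $(\tau,z)$, a Kulikov family $\cX\to\Delta\times V$, and a nonempty open set $\mathcal K\subset\Lambda_\R$, such that:
\begin{enumerate}
\item The fibers over $t\neq0$ are hyperk\"ahler. They have a multivalued marking in $\fM$ with periods $\sigma(\tau,z,\frac m{2\pi i}\log t)$.
\item The conclusions of Lemma \ref{lem:hodge} hold.
\item There is a linear section $a\mapsto\tilde a$ of $H^2(\cX,\Q)\to J^\perp_\Q$ with the following property. If $a\in\mathcal K+J_\R$ and $a\cdot\sigma(b)=0$ for some $b\in\Delta\times V$, then $\tilde a$ is K\"ahler on every component of $\cX_b$.
\end{enumerate}
\end{definition}

Pull a chart back to a polydisc $B'$ that does not map into $t=0$, and let $a\in J^\perp_\Q$ satisfy $a\cdot\sigma=0$ on $B'$. The image of $\tilde a$ in the locally free sheaf $R^2f_*\cO$ vanishes. So a multiple of $\tilde a$ is the class of a line bundle. By (3), this bundle is relatively ample if $a\in\mathcal K+J_\R$.

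\begin{prop}\label{prop:chart}
Let $S\to\Delta$ be a projective Kulikov model of a marked type II degeneration. Its limit point lies in a chart whose singular fibers have the same dual complex as $S_0$.
\end{prop}

\begin{proof}
\emph{Step 1: the family.} Felten and Petracci \cite[Thm.~1.1]{FP22} proved that log smooth deformations of a proper, saturated, log smooth space with trivial log canonical bundle are unobstructed. So $S_0$ has a versal log deformation over $\CC[[t,s_1,\dots,s_r]]$. Here the $\partial/\partial s_i$ map to a basis of $H^1(S_0,T_{\log})$, and $r=b_2-2$ by Lemma \ref{lem:hodge}. We choose the coordinates so that $s=0$ is the completion of $S$.

We pass to an analytic family by approximation, as in \cite[App.~B]{RS20}. Let $\mathrm{Def}$ be the Kuranishi space of the compact complex space $S_0$. The locally trivial deformations form a closed subspace $\mathrm{Def}^{lt}$ \cite{FK87}. The formal family is induced by a formal map $\varphi$ to $\mathrm{Def}$. By versality we can take $\varphi=\varphi_0(t)+\sum s_i\varphi_i$, where $\varphi_0$ converges and induces $S$. The equations of $\mathrm{Def}^{lt}$ pull back to multiples of $t$. By Artin's theorem \cite{Ar68}, some convergent map has the same properties and agrees with $\varphi$ modulo $(t,s)^3$.

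Let $f\colon\cX\to B$ be the induced family. It contains $S$ and is locally trivial over $t=0$. Near a singular point of $S_0$, it therefore has an equation $x_0\cdots x_k=tg$, and $g$ is a unit because $S$ is smooth. Its canonical bundle is trivial, since this holds on $S_0$ and $H^1(S_0,\cO)=0$. Thus $f$ is a Kulikov family.

The Kodaira--Spencer classes of the $\partial/\partial s_i$ in $H^1(S_0,T_{\log})$ are the same as for the formal family. Indeed, local lifts in the two families differ along $S$ by vector fields sending $t$ into $(t^2)$, and these restrict to sections of $T_{\log}$ on $S_0$.

\emph{Step 2: the periods.} Contraction with $\sigma$ identifies $T_{\log}$ with $\Omega^1_{\log}$. By Griffiths' formula, it sends the Kodaira--Spencer class of a vector field to the derivative of $\sigma$ in $F^1/F^2$, up to sign. By \eqref{eq:period}, no nonzero combination of the $\partial/\partial s_i$ can then annihilate $\tau$, $z$ and $w_0$ at the origin. Hence $(t,\tau,z,w_0)$ are coordinates on $B$.

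\emph{Step 3: K\"ahler forms.} Choose the section $a\mapsto\tilde a$ so that $\tilde h$ is ample on $S$ for some $h$. Represent $\tilde a$ by a closed real form $\eta(a)$, linear in $a\in J^\perp_\R$, such that $\eta(h)|_S$ is K\"ahler. Put $\zeta=\eta(e_1)^{0,2}$.

The class of $\eta(a)^{0,2}-(a\cdot\sigma)\zeta$ in $H^2(\cX,\cO)=H^0(B,R^2f_*\cO)$ vanishes on the open set of K\"ahler fibers. So it is zero, and
$$\eta(a)^{0,2}=(a\cdot\sigma)\zeta+\bar\partial\alpha(a),$$
with $\alpha(a)$ linear in $a$. The form $\alpha(h)|_S$ is $\bar\partial$-closed and $H^1(S,\cO)=0$, so we can arrange that $\alpha(h)|_S=0$. Define
$$\omega(a)=\eta(a)-d\alpha(a)-d\overline{\alpha(a)}.$$
This closed real form has $(0,2)$-part $(a\cdot\sigma)\zeta$, and $\omega(h)|_S$ is K\"ahler.

By compactness of $S_0$, for $a$ near $h$ and over a fixed neighborhood of $0\in B$, the form $\omega(a)$ is positive on all complex lines in $\bigcap_i\ker ds_i$. If moreover $a\cdot\sigma(b)=0$, it is a K\"ahler form on each component of $\cX_b$.

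Let $\mathcal K$ be a small neighborhood of the image of $h$ in $\Lambda_\R$. Since $\mathrm{Im}\,\tau\neq0$, every element of $\mathcal K$ has a unique lift $a\in J^\perp_\R$ with $a\cdot\sigma(b)=0$. This lift is near $h$ when $b$ is near $0$. This proves (3), and shows that all smooth fibers are K\"ahler, hence hyperk\"ahler. Restricting to $w_0=w_0(0)$ and rescaling $t$ gives the chart.
\end{proof}

We can change the marking of a chart by $E(e_i,\lambda)$ with $\lambda\in\Lambda$. By \eqref{eq:heis}, after multiplying $t$ by a unit, this gives a chart with the same $\mathcal K$, in which $z$ is translated by $\lambda$ or $\tau\lambda$. Likewise, an element $u\in\Mon$ fixing the $e_i$ and $e_i^*$ gives a chart with data $uV$ and $u\mathcal K$.

\section{Limits of Kulikov models}\label{sec:limit}

We use the analytic minimal model program in the following form. A klt pair which is projective over a germ, and whose log canonical divisor is relatively big, has a log canonical model. A klt germ has a small $\Q$-factorialization. See \cite[Thms.~1.8, 1.24]{Fu22}, and \cite{DHP24} for finite generation.

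\begin{prop}\label{prop:limit}
Let $B$ be a bidisc with coordinates $(t,s)$, and let $\bar\cX\to B$ be projective. Assume that its restriction $\cX^\circ$ over $B^\circ=B\setminus\{0\}$ is smooth over $t\neq0$, and is a Kulikov family near each point of $B^\circ$ with $t=0$. Assume that the smooth fibers are hyperk\"ahler with periods
$$\sigma\big(\tau_0,\ z_0+s^k\ell,\ \tfrac m{2\pi i}\log t\big),$$
where $\ell\in\Lambda$, $k\geq1$ and $(\tau_0,z_0)$ is torsion. Then the degeneration over $s=0$ has a projective Kulikov model, with the same dual complex as for $s\neq0$.
\end{prop}

\begin{proof}
\emph{Step 1: an equidimensional model.} Let $\tilde\cX$ be a projective resolution of the closure of $\cX^\circ$ which is an isomorphism over $B^\circ$. Let $F_i$ be the prime divisors over the origin. By Lemma \ref{lem:hodge}, the form $\Theta=\sigma^n\wedge dt\wedge ds$ generates $\omega_{\cX^\circ}$.

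By the Fujiki relation and \eqref{eq:norm}, the integral of $|\sigma^n|^2$ over a fiber is $O(|\log|t||^n)$. So $|ts|^{2\varepsilon-2}|\Theta|^2$ is integrable for every $\varepsilon>0$. Hence $\Theta$ is holomorphic on $\tilde\cX$, and
$$a_i:=\ord_{F_i}\Theta\geq\ord_{F_i}(ts)-1\geq1.$$

Let $\cL$ be the pullback of a relatively ample bundle on $\bar\cX$. Cutting $\tilde\cX$ by $2n$ general very ample divisors gives a surface which is generically finite over $B$. On it, the curves cut out by the $F_i$ have negative definite intersection matrix. Computing on this surface, define $c_i$ by $(\cL+\sum c_iF_i)\cdot F_j=0$ for all $j$.

Suppose that a meromorphic section of $\cL^p$ is holomorphic on $\cX^\circ$ and has pole order $b_i$ along $F_i$. Then $(p\cL+\sum b_iF_i)\cdot F_j\geq0$ for all $j$, so $b_i\leq pc_i$. Choose a small rational $\varepsilon>0$ with $\varepsilon c_i<a_i$ for all $i$. Since $K_{\tilde\cX}=\sum a_iF_i$, every $F_i$ lies in the stable base locus of $K_{\tilde\cX}+\varepsilon\cL$.

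The log canonical model $\cX^c$ of this divisor over $B$ therefore contracts all the $F_i$. It contains $\cX^\circ$ with complement of codimension two. Its canonical sheaf is generated by $\Theta$, so its singularities are canonical, hence rational. We may assume that $\pi\colon\tilde\cX\to\cX^c$ is a morphism.

\emph{Step 2: descent of cohomology classes.} We argue as in \cite[\S12.1]{KM92}. Rationality and the exponential sequence give $R^1\pi_*\Z=0$ and $R^2\pi_*\Z\cong R^1\pi_*\cO^*$. So a class in $H^2(\tilde\cX,\Q)$ comes from $\cX^c$ if it vanishes on the fibers of $\pi$. Moreover, the second cohomology of such a fiber is spanned by Chern classes, and is therefore pure of weight two.

By the local invariant cycle theorem for projective morphisms \cite{Sa88}, the group $H^2(\tilde\cX,\Q)=H^2(\tilde\cX_0,\Q)$ surjects onto $J^\perp_\Q$. This is a morphism to the limit mixed Hodge structure along $s=0$, in which $W_1=J_\Q$. By strictness, $e_1$ and $e_2$ lift to classes of weight at most one. These vanish on the fibers of $\pi$, so they come from $\cX^c$.

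Since $(\tau_0,z_0)$ is torsion, there is $\ell'\in\ell+J_\Q$ with $\ell'\cdot\sigma=0$ along $s=0$. Lift a multiple of $\ell'$ to $\gamma\in H^2(\tilde\cX,\Z)$. Locally on $\cX^c$, the class $\gamma$ is the Chern class of a line bundle $\cM$, unique up to isomorphism. Write $(\pi_*\cM)^{\vee\vee}=\cO(D)$ with $D$ effective. The algebra $\bigoplus_p\cO(pD)$ is finitely generated, as one sees from the log canonical model of $\varepsilon D$ on a small $\Q$-factorialization.

The resulting small modifications glue to a proper map $\cX\to\cX^c$, which is an isomorphism over $B^\circ$. Locally on $\cX^c$, the strict transform of $D$ is $\Q$-Cartier and relatively ample. On a common resolution, its pullback differs from $\cM$ by an exceptional $\Q$-divisor. These divisors glue, by uniqueness of $\cM$. After subtracting their class, $\gamma$ descends to a class $\gamma'\in H^2(\cX,\Q)$ which is ample on the fibers of $\cX\to\cX^c$. In particular $e_1$, $e_2$ and $\ell$ all lift to $H^2(\cX,\Q)$.

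\emph{Step 3: local triviality.} Write $f\colon\cX\to B$. The space $\cX$ again has rational singularities and trivial canonical sheaf. So $R^2f_*\cO_\cX$ is a higher direct image of $\omega_{\tilde\cX}$, and is torsion free by \cite{Ta95}.

By \eqref{eq:period}, the derivative $\partial\sigma/\partial s$ is an $\cO_B$-linear combination of $\ell$ and $e_1$. By Step 2 it lifts to $H^2(\cX,f^{-1}\cO_B)$. Its image in $H^2(\cX,\cO_\cX)$ vanishes over $t\neq0$ by Griffiths transversality, hence is zero. So it comes from a class
$$\eta\in H^1(\cX,\cO_\cX/f^{-1}\cO_B).$$

On $\cX^\circ$, taking Hamiltonian vector fields for $\sigma$ defines a map $\cO/f^{-1}\cO_B\to T_{\log}$. Let $\theta\in H^1(\cX^\circ,T_{\log})$ be the Kodaira--Spencer class of $\partial/\partial s$. By Griffiths' formula, $\theta$ agrees up to sign with the image of $\eta$ on every smooth fiber. By Lemma \ref{lem:hodge}, over $B^\circ$ we have $f_*T_{\log}=0$ and $R^1f_*T_{\log}$ is locally free. So the two classes agree up to sign in $H^1(\cX^\circ,T_{\log})$.

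Each point of $\cX_0$ has a neighborhood $U$ on which $\eta$ vanishes. Thus $\theta$ vanishes on $U\cap\cX^\circ$, and there is a vector field $\xi$ on this set with $\xi(t)=0$ and $\xi(s)=1$. By normality, $\xi$ extends to $U$. Its flow identifies $\cX$, locally and over $B$, with the product of the slice $S=\{s=0\}$ and the $s$-disc.

The slices $s\neq0$ are semistable, hence so is $S$. The normalized strata are smooth and proper over the $s$-disc, so $S_0$ has smooth components and the same dual complex. By adjunction, $\omega_S$ is trivial.

\emph{Step 4: projectivity.} By the choice of $\ell'$, the class $\gamma'|_S$ has type $(1,1)$ on the smooth fibers. As $R^2f_*\cO_S$ is torsion free, a multiple of it is the class of a line bundle. This bundle is relatively ample over $\cX^c$, so $S$ is projective over $\Delta$.
\end{proof}

\section{Moving along the boundary}\label{sec:boundary}

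\subsection{Change of residue field}
Let $R$ be a complete discrete valuation ring of residue characteristic zero. We call a polarized variety over its fraction field \emph{potentially Kulikov} if, over a finite extension of $R$, it has a projective Kulikov model to which a power of the polarization extends as an ample bundle.

\begin{lemma}\label{lem:descent}
Let $R\subset R'$ be an extension of such rings. A polarized variety over the fraction field of $R$ is potentially Kulikov if and only if it becomes so over $R'$. The two models can be chosen with PL-homeomorphic geometric dual complexes.
\end{lemma}

\begin{proof}
One direction follows from Lemma \ref{lem:KKMS}. For the other, after finite extensions of both rings, we may assume that the model exists over $R'$ and that the ramification index is one. By N\'eron desingularization \cite[\S3.6]{BLR90}, $R'$ is a filtered colimit of smooth $R$-algebras.

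The model, its strata, its \'etale local equations, the ample bundle, the volume form and the identification of the generic fiber are all defined over one of these algebras. This algebra has nonempty special fiber. By Hensel's lemma it has a point over a finite unramified extension of $R$, and we pull back along this point.
\end{proof}

\subsection{Torsion points}

\begin{prop}\label{prop:torsion}
Assume that $\Lambda$ has rank at least two, and that some chart contains a point $(\tau_0,z_1)$. Then every torsion point $(\tau_0,z_0)$ lies in a chart, with a PL-homeomorphic dual complex.
\end{prop}

\begin{proof}
\emph{Step 1: a line through both points.} Shrink $\mathcal K$ so that it is relatively compact in the cone of positive vectors. Only finitely many $\lambda\in J^\perp/J$ with $-c_0\leq\lambda^2<0$ are orthogonal to a point of $\mathcal K$. Also, for every $\varepsilon>0$ there is a finite set of nonzero characters of $\Lambda_\R/\Lambda$ such that a subtorus annihilated by none of them is $\varepsilon$-dense.

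Choose a rational $h\in\mathcal K$ which is orthogonal to none of these $\lambda$ and proportional to none of these characters. Then choose $\ell\in\Lambda\cap h^\perp$ outside the kernels of the characters. For small $\varepsilon$, the line $z_0+\CC\ell$ meets a translate of the chart by $\Lambda+\tau_0\Lambda$. We replace the chart by this translate.

Since $z_0$ is torsion, we can add an element of $J_\Q$ to $h$ so that $h\cdot\sigma=0$ on the connected surface
$$\Sigma=\{\sigma=\sigma(\tau_0,z_0+s\ell,w)\mid\sigma\cdot\bar\sigma>c\}.$$
We claim that, for large $c$, no $\beta\in L$ with $-c_0\leq\beta^2<0$ is orthogonal to $h$ and to a point $\sigma\in\Sigma$. By the choice of $h$, such a $\beta$ does not lie in $J^\perp$, so $\beta\cdot e_i\neq0$ for some $i$. The Cauchy--Schwarz inequality in the negative definite space $\langle\sigma,\bar\sigma,h\rangle^\perp$ gives
$$1\leq(\beta\cdot e_i)^2\leq2c_0\,|e_i\cdot\sigma|^2/(\sigma\cdot\bar\sigma).$$
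This is false for large $c$, which proves the claim. By (T1) and (T2), every point of $\Sigma$ is now the period of a unique member of $\fM$ on which $h$ is ample.

\emph{Step 2: a boundary curve.} The coarse moduli space of these polarized manifolds is a Zariski open subset of an arithmetic quotient $\Gamma\backslash\mathcal D$, where $\Gamma$ is the stabilizer of $h$ in $\Mon$ \cite[Thm.~1.10]{Ma11}. Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index. The moduli stack with $\Gamma'$-level structure is a gerbe with finite band over the corresponding open subset of $\Gamma'\backslash\mathcal D$.

Replace $\ell$ by a multiple, so that $E(e_1,\ell)$ and $E(e_2,\ell)$ lie in $\Gamma'$. By \eqref{eq:heis}, their commutator translates $w$ by $\pm\ell^2\neq0$. The quotient of $\Sigma$ by the group they generate is thus a punctured neighborhood of the zero section in a line bundle over the elliptic curve $C=\CC/(\Z+\tau_0\Z)$. A local fiber coordinate is $q=\exp(2\pi iw/|\ell^2|)$.

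By Borel's theorem \cite{Bo72}, the map from this quotient to the Baily--Borel compactification of $\Gamma'\backslash\mathcal D$ extends holomorphically over the zero section. Expanding along the zero section, we get a point of the moduli space over the fraction field of a complete discrete valuation ring $R$ with residue field $\CC(C)$.

For each point of $C$, with local coordinate $s$, there is an extension $R\subset\CC(\{s\})[[q]]$. At a point lying in the chart, our polarized variety is potentially Kulikov over this extension, by the remark after Definition \ref{def:chart}. By Lemma \ref{lem:descent}, it is potentially Kulikov over $R$. It is therefore so at the point $s=0$ corresponding to $z_0$.

\emph{Step 3: the limit.} Put $O=\CC\{s,t\}$ with $t^e=q$. We have a morphism from $\Spec O[1/t]$ to the moduli space with level structure. This scheme has fundamental group $\hat\Z$ by Abhyankar's lemma, and its second cohomology with constant finite coefficients vanishes by purity. So for suitable $e$ the gerbe has a section over it. This is a smooth projective family over $O[1/t]$, polarized by a line bundle $\cL$ of class proportional to $h$.

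Every finite extension of $\CC(\{s\})((t))$ is contained in one obtained by extracting roots of $s$ and $t$. After extracting such roots, we may assume that the family has a Kulikov model over $\CC(\{s\})[[t]]$, and that $\cL$ is very ample on both the family and this model.

The two direct images of $\cL$ glue to a vector bundle on the punctured spectrum of $O$. It extends to a free $O$-module, since $O$ is regular of dimension two. The closure of the family in the associated projective space restricts to the given family and to the given model. So it satisfies the assumptions of Proposition \ref{prop:limit}. We obtain a projective Kulikov model with limit point $(\tau_0,z_0)$, and Proposition \ref{prop:chart} gives the chart.
\end{proof}

\subsection{The action of the monodromy group}
From now on, $\Lambda$ has rank at least three and is isotropic. For each nonzero isotropic $e\in\Lambda$, choose $a\in\Lambda\cap e^\perp$ with $a^2<0$ such that $u_e=E(e,a)$ lies in $\Mon$. Then $u_e$ is unipotent, preserves $\Lambda$, and satisfies
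\begin{equation}\label{eq:square}
(u_e-1)^2x=-a^2(x\cdot e)\,e.
\end{equation}
It acts on the compact torus $\mathbb T=\Lambda_\CC/(\Lambda+\tau_0\Lambda)$.

\begin{lemma}\label{lem:weyl}
Let $u=u_e$ and $y\in\mathbb T$. Let $H$ be the closed subgroup generated by the points $(u-1)^jy$ with $j\geq1$. Then every point of $y+H^\circ$, and in particular $y$ itself, is a limit of $u^ky$ along a sequence $k\to\infty$.
\end{lemma}

\begin{proof}
We have $u^ky-y=\sum_{j\geq1}\binom kj(u-1)^jy$. This lies in $H^\circ$ when $k$ runs through the multiples of a suitable integer. A character of $H$ which is nontrivial on $H^\circ$ has an irrational value on some $(u-1)^jy$. By Weyl's theorem on polynomial sequences, the sequence is equidistributed in $H^\circ$.
\end{proof}

\begin{lemma}\label{lem:dynamics}
Every nonempty closed subset $Z\subset\mathbb T$ which is invariant under all $u_e$ contains a torsion point.
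\end{lemma}

\begin{proof}
Choose a coset $x+S\subset Z$, with $S$ a subtorus of maximal dimension. Let $G$ be the closed subgroup generated by $x$ and $S$. Almost every $y\in x+S$ generates a dense subgroup of $G$. By Lemma \ref{lem:weyl}, it follows that $Z$ contains $x+S+(u_e-1)G^\circ$. By maximality, $(u_e-1)G^\circ\subset S$ for all $e$.

The isotropic vectors span $\Lambda_\Q$, and for any two of them there is a third which is orthogonal to neither. So the products of the rank one operators \eqref{eq:square} span $\mathrm{End}(\Lambda_\Q)$. In particular, some nonzero integer is an integral combination of such products. Hence $G^\circ=S$, and $x+S$ contains a torsion point.
\end{proof}

\subsection{Proof of Theorem \ref{thm:propagate}}
After base change, both monodromies are unipotent. We mark $X$ and $X'$ in the same component $\fM$, with the same $J$ and $\tau_0$. We only consider charts whose dual complex is PL-homeomorphic to that of $\cX'$.

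\subsubsection{}
The points of $\mathbb T$ lying in a chart form an open set, which is invariant under all $u_e$. It is nonempty by Proposition \ref{prop:chart}, so it contains all torsion points by Proposition \ref{prop:torsion}. By Lemma \ref{lem:dynamics}, its complement is empty. Thus the limit point $(\tau_0,z_0)$ of $X$ lies in a chart.

By \eqref{eq:w0}, after base change the period map of $X$ lifts to an arc in the base of this chart. Let $\mathcal Z\to\Delta$ be the pullback of the family. For $t\neq0$, the marked manifolds $\mathcal Z_t$ and $X_t$ have the same period. By Lemma \ref{lem:KKMS}, every base change of $\mathcal Z$ has a semistable toroidal resolution with trivial canonical bundle. It has the required dual complex, and the logarithmic symplectic form pulls back to it. It remains to compare $\mathcal Z$ with $X$.

We use the following standard fact. Two degenerations whose fibers are isomorphic (respectively birational) for very general $t$ become so after a finite base change. Indeed, both are defined over a countable subfield of $K$, and evaluation at a very general $t$ embeds this subfield in $\CC$.

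After base change, the N\'eron--Severi group $\NS$ of a very general fiber is generated by line bundles on $X$. It lies in $J^\perp$ and embeds isometrically in $\Lambda_\Q$.

\subsubsection{The case $\rho(X)=b_2-4$}
Here $\NS_\Q\cong\Lambda_\Q$, so a rational point of $\mathcal K$ lifts to $\NS_\Q$. By the remark after Definition \ref{def:chart}, $\mathcal Z$ is projective. By (T1), its generic fiber is birational to $X$ after base change.

\subsubsection{The case $\rho(X)<b_2-4$}
Let $p\colon\Lambda_\R\to\NS_\R$ be the orthogonal projection. Its kernel is nonzero and negative definite, so every ample class is the image of a real isotropic vector. Rational points are dense in the isotropic cone. Hence there is an isotropic $e\in\Lambda$ such that $p(e)$ is ample.

Let $\omega\in\mathcal K$. Since $\mathcal Z_t$ and $X_t$ have the same positive cone, $\omega\cdot e>0$. By \eqref{eq:square}, the rays spanned by $u_e^k\omega$ converge to the ray of $e$. So $p(u_e^k\omega)$ is ample for all large $k$. By Lemma \ref{lem:weyl}, applied to $u_e^{-1}$, there are arbitrarily large $k$ for which a translate of the image of our chart under $u_e^k$ again contains $(\tau_0,z_0)$. We may therefore choose the chart so that $p(\omega)$ is ample.

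For very general $t$, the manifold $\mathcal Z_t$ has a K\"ahler class in $\omega+J_\R$. This class has the same degree as $p(\omega)$ on every curve of $X_t$. By (T3) it is K\"ahler on $X_t$, and by (T1) we get $\mathcal Z_t\cong X_t$.

A multiple of the polarization of $X$ is the class of a line bundle on $\mathcal Z$, by the remark after Definition \ref{def:chart}. This bundle is ample on a very general fiber. The sections of a high power therefore define a meromorphic map from $\mathcal Z$ to $\PP^r\times\Delta$, which embeds the fibers outside a discrete subset of $\Delta$. After shrinking $\Delta$, the space $\mathcal Z$ is thus a model of a degeneration. This degeneration is isomorphic to $X$ after base change. \qed

\subsection{Proof of Theorem \ref{thm:main}}
The lattice $L$ is the sum of an even unimodular lattice containing three hyperbolic planes and of $\langle-2r\rangle$. Here $r=n+1$ for generalized Kummer type, and $r=n-1$ for $K3^{[n]}$-type. We have $2r=d(X)^2\,|\det(J^\perp/J)|$. The lattice $J^\perp/J$ is even of odd rank, so its determinant is even. Hence $d(X)^2$ divides $r$, and $d(X)=1$ if $r$ is squarefree.

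For both deformation types, $\Mon$ contains all integral Eichler transvections (\cite[\S9]{Ma11}, \cite{Ma23}). In an even lattice containing two orthogonal hyperbolic planes, these act transitively on the isotropic vectors $e$ with $e\cdot L=\Z$ \cite[Prop.~3.3]{GHS09}.

We apply this first to $e_1$, and then to the projection of $e_2$ to the complement of a hyperbolic plane containing $e_1$. One more transvection removes the multiple of $e_1$ in $e_2$. This shows that $\Mon$ acts transitively on the ordered bases of isotropic planes of divisibility one. It also shows that $J^\perp/J$ contains a hyperbolic plane.

By Theorem \ref{thm:propagate}, it now suffices to find, for each $\tau_0$, one degeneration of divisibility one with a projective Kulikov model. Let $E=\CC/(\Z+\tau_0\Z)$ and $A_t=E\times\CC^*/t^\Z$. The isotropic lattice of $A$ is $H^1(E,\Z)$ as a Hodge structure. Since $H^2(A_t,\Z)$ is a unimodular summand of $H^2(\Kum^n(A_t),\Z)$, Theorem \ref{thm:kummer} gives the required model for generalized Kummer type.

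Next let $S=\Kum^1(A)$. Its isotropic lattice has the same Hodge structure, because $H^2(A_t,\Z)(2)$ is primitive in $H^2(S_t,\Z)$. By Theorem \ref{thm:kummer} it has a projective Kulikov model. The special fiber is a chain by Kulikov's classification, hence bipartite. Proposition \ref{prop:hilb} gives the required model of $\Hilb^n(S)$.

Finally, the dual complex of a projective Kulikov model is the essential skeleton of its generic fiber \cite{MN15}. For these two degenerations, it is PL-homeomorphic to the $n$-simplex by \cite[\S1.7]{BM19}. \qed

\section{Degenerations without a Kulikov model}\label{sec:counter}

In this section we prove Theorem \ref{thm:counter}. The obstruction is a Brauer class. It would be unramified along all components of a Kulikov model, yet it is ramified elsewhere, and this contradicts purity.

\subsection{The example}
Let $E$ be an elliptic curve, $L_E$ a line bundle of degree $dk$, and $c\in E$ a point of order $dk$. Translation by $c$ preserves $L_E$. So $W=H^0(E,L_E)$ has a linear automorphism $\phi$ which translates zero divisors by $c$. Put
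$$A_t=(E\times\CC^*)\big/\big((z,u)\sim(z-c,t^Mu)\big).$$
A base change only multiplies $M$. By Lemma \ref{lem:KKMS}, it suffices to treat the case where $d$ divides $M$.

The series
\begin{equation}\label{eq:theta}
\theta=\sum_{j\in\Z}\theta_ju^j,\qquad\theta_j\in W,\qquad\theta_{j+d}=t^{Mj}\phi(\theta_j),
\end{equation}
are the sections of an ample line bundle $\cL$ on $A$. Thus $|\cL|=\PP(W^d)$ has dimension $d^2k-1=n$, and its smooth members have genus $g=n+2$. The class of $\cL$ is primitive. Indeed, a $p$-th root would restrict to a bundle of degree $dk/p$ on $E$ which is invariant under translation by $c$, and this forces $p=1$.

Let $\mathbf M$ be the moduli space of sheaves on $A$ with Mukai vector $v=(0,c_1(\cL),d)$, stable for a generic polarization. Let $X$ be a fiber of its Albanese map. By Yoshioka \cite{Yo01}, $X$ is of generalized Kummer type and dimension $2n$, and $H^2(X_t,\Z)\cong v^\perp$. In particular, $X$ is of type II.

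We choose the fiber so that its points over a smooth curve $C\in|\cL|$ are the divisor classes of degree $n+1+d$ on $C$ with sum zero in $A$. Let $\alpha\in\mathrm{Br}(X)$ be the obstruction to the existence of a universal sheaf. At a point of $\Pic_C$ over a field, $\alpha$ is the obstruction to representing this point by a line bundle. It vanishes if $C$ has a rational point.

\subsection{Valuations of minimal weight}
Let $\Omega$ be a volume form on a variety over $K$. Let $D$ be a component of multiplicity $e$ in the special fiber of a regular model. The \emph{weight} of the corresponding divisorial valuation is $\big(1+\ord_D(\Omega\wedge\frac{dt}t)\big)/e$, see \cite{MN15}. It is preserved by base change and by generically finite dominant maps. On a Kulikov model, or on a product of Kulikov models, the divisorial valuations of minimal weight are the monomial ones (compare \cite{BM19}).

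\begin{lemma}\label{lem:unramified}
Suppose that a degeneration birational to $X$ has a Kulikov model. Let $\nu$ be the valuation of a component of its special fiber. Then $\alpha$ is unramified at $\nu$.
\end{lemma}

\begin{proof}
Let $\cC\to\mathcal B$ be the family of smooth curves algebraically equivalent to $\cL$. The tangent space of $\mathcal B$ at $C$ is $H^0(C,\omega_C)$, which is dual to the tangent space of $\Pic_C$. So each $\Pic^e(\cC/\mathcal B)$ has a canonical volume form. Up to a constant, it is the top power of Mukai's symplectic form. Consider the maps
$$X\times A\times\hat A\dashrightarrow\Pic^{n+1+d}\longrightarrow\Pic^0\longleftarrow\Pic^g\longleftarrow\cC^g_{\mathcal B}\longrightarrow A^g.$$
The first translates and twists a sheaf, and comes from an \'etale cover of $\mathbf M$. The two maps to $\Pic^0$ send a bundle $\cM$ of degree $e$ to $\cM^{2g-2}\otimes\omega_C^{-e}$. The last two are the Abel map and the evaluation map. The volume forms of $\Pic^g$ and $A^g$ both pull back to $\det(\omega_i(p_j))\wedge db_1\wedge\dots\wedge db_g$, where $\omega_i\in H^0(\omega_C)$ corresponds to $\partial/\partial b_i$. Thus all five maps are generically finite and dominant, and preserve volume forms up to constants.

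Take the product of $\nu$ with the valuations of the identity components of the N\'eron models of $A$ and $\hat A$. It has minimal weight, and we transport it along the diagram. Let $C=\{\theta=0\}$ be the curve given by the generic point of $X$, and let $a$ be the generic point of the factor $A$. Over a finite extension, we obtain points $p_1,\dots,p_g\in C+a$ which define a valuation of minimal weight on $A^g$. Write $p_i=(z_i,u_i)$, with $u_i$ of valuation $x_i\in\Q$. Since this valuation is monomial, the reductions of the points $(z_i,u_it^{-x_i})\in E\times\mathbb G_m$ generate a field of transcendence degree $2g$ over $\CC$.

Let $\bar\theta_j$ be the reduction of $t^{-\nu(\theta_j)}\theta_j$. The reduction of $p_i-a$ satisfies the nontrivial equation
\begin{equation}\label{eq:initial}
\sum_{j\,:\ \nu(\theta_j)+jx\text{ minimal}}\bar\theta_ju^j=0
\end{equation}
for $x=x_i$. Call $j$ \emph{active} if it occurs in \eqref{eq:initial} for some $x$. This only depends on $j$ modulo $d$. We normalize $\theta$ so that one coordinate of one active $\bar\theta_j$ equals $1$. Let $\delta\leq n$ be the transcendence degree of the field generated by the coordinates of the active $\bar\theta_j$. The equations \eqref{eq:initial} give $2g\leq\delta+2+g$, so $\delta=n$.

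Hence all $j$ are active, and $(\bar\theta_0,\dots,\bar\theta_{d-1})$ is a generic point of $\PP(W^d)$. Take the integer $x=\nu(\theta_0)-\nu(\theta_1)$. The indices in \eqref{eq:initial} then form an interval $[j,j']$, and $1\leq j'-j\leq d$ by \eqref{eq:theta}. The sections $\bar\theta_j$ and $\bar\theta_{j'}$ have simple zeros and no common zero. So the curve $\bar\theta_j+\bar\theta_{j'}u^{j'-j}=0$ in $E\times\PP^1$ is geometrically integral. It is a specialization of the curve $C_0$ defined by \eqref{eq:initial}, so $C_0$ is geometrically integral over the residue field $\kappa$ of $\nu$.

The generic point of $C_0$ defines an extension of $\nu$ to the function field of $C$, with ramification index one. The class $\alpha$ vanishes over this field, since $C$ has a point there. So its residue vanishes in $H^1(\kappa(C_0),\Q/\Z)$. As $\kappa$ is algebraically closed in $\kappa(C_0)$, the residue is zero.
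\end{proof}

\subsection{A ramified point}

\begin{lemma}\label{lem:ramified}
There is a discrete valuation ring dominating $\CC\{t\}$, and a point of $X$ over its fraction field, at which $\alpha$ has nonzero residue.
\end{lemma}

\begin{proof}
\emph{Step 1: a curve with conjugate components.} For $i\in\Z/d$, consider divisors on $E$ of the form
$$P_i=[x_i]+[y_i]+\sum_{l=1}^{k-2}[r_{il}],\qquad Q_i=[x_{i-1}+c]+[y_{i+1}+c]+\sum_{l=1}^{k-2}[r_{il}+c].$$
We impose the conditions $P_i\sim Q_i$ and $\sum P_i\in|L_E|$. The first says that $x_i-y_{i+1}=b+ikc$ for some $b\in E$, which is consistent since $dkc=0$. The second then prescribes the point $db+2\sum y_i+\sum r_{il}$. By the assumption on $d$ and $k$, the coefficients of this expression are coprime. So the solutions form an irreducible variety. For a general solution, $\sum P_i$ is reduced and $P_i$ is disjoint from $Q_i$.

Let $\theta_0\in W$ have divisor $\sum P_i$. Choose rational functions $g_i$ with divisors $Q_i-P_i$ and with $\prod g_i=\phi(\theta_0)/\theta_0$. All these choices form an irreducible variety. Let $\kappa'$ be its function field. The group $G=\Z/d$ acts faithfully on $\kappa'$ by shifting indices, and we let $\kappa$ be the fixed field. The polynomial
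$$\theta_0\prod_i(1+g_iu)=\theta_0+\theta_1u+\dots+\theta_{d-1}u^{d-1}+\phi(\theta_0)u^d$$
defines a $\kappa$-point of $\PP(W^d)$.

Its zero locus in $E\times\PP^1$ is the union of the curves $C_i=\{1+g_iu=0\}\cong E$. Since the $g_i$ can be rescaled with fixed product, any two of these curves meet transversally in $2k$ points, and there are no triple points.

Take a general lift of our point to $R=\kappa[[t]]$. Let $\cC$ be the closure of the corresponding curve in Mumford's model of $A$. It is regular at the points of $C_i\cap C_j$ because the lift is general. For $0<\ord u<M$, the leading term of \eqref{eq:theta} is $\theta_0$, which has simple zeros. So $\cC$ is regular and semistable.

Its geometric special fiber consists of the $C_i$, together with a chain of $M-1$ rational curves starting at each point of each $P_i$. The chains starting at $x_i$, $y_i$ and $r_{il}$ end on $C_{i+1}$, $C_{i-1}$ and $C_i$, respectively. All components are defined over $\kappa'$, and $G$ permutes them freely.

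\emph{Step 2: a multidegree.} Give the label $\lambda=i\in\Z/d$ to $C_i$ and to the chains starting on it. Let $\gamma\in G$ be the generator that raises labels by one. Each component $F$ also has a position $\mathrm{pos}(F)\in\Z/M$, namely the value of $\ord u$ on it.

Let $D$ be the sum of the components with label $0$. Then $\sum_i\gamma^iD$ is the whole fiber. Multidegrees form a free $\Z[G]$-module, so the multidegree of $\cO(D)$ equals $\gamma\mathbf m-\mathbf m$ for some multidegree $\mathbf m$. For any function $\psi\colon\Z/M\to\Z/d$, it follows that
$$\sum_F\psi(\mathrm{pos}F)\,\mathbf m(F)=\sum_F\psi(\mathrm{pos}F)\,\lambda(F)\,(D\cdot F)\quad\text{in }\Z/d.$$
On the right, the contributions of the chains starting at $x_0$ and $y_0$ cancel. So do those of the chains starting at $x_{-1}$ and $y_1$. The points of $C_0\cap C_i$ contribute $2k\,\psi(0)\sum_ii=0$.

Taking $\psi=1$, and then $\psi$ the reduction map, shows that the total degree of $\mathbf m$ and the sum $\sum_F\mathbf m(F)\,\mathrm{pos}(F)$ are both divisible by $d$. By adding a $G$-invariant multidegree, we arrange that the total degree is $n+1+d$ and that this sum is zero in $\Z/M$.

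\emph{Step 3: the point.} Let $\mathcal Q$ be the largest separated quotient of $\Pic_{\cC/R}$. It is a smooth group scheme with identity component $\Pic^0_{\cC/R}$. The geometric components of its special fiber correspond to multidegrees modulo those of vertical divisors \cite[\S\S9.5, 9.6]{BLR90}. The class of $\mathbf m$ is Galois invariant, so it defines a geometrically irreducible component $\mathcal Q_{\mathbf m}$ over $\kappa$.

The summation map extends to a map from $\mathcal Q$ to the N\'eron model of $A$. By Step 2, it sends $\mathcal Q_{\mathbf m}$ to the identity component $E\times\mathbb G_m$. The homomorphism $\Pic^0(\cC_0)\to E\times\mathbb G_m$ is surjective with connected kernel. Indeed, its composition with the Abel map of $C_0$ minus the nodes is a translate of the inclusion, and this is surjective on first homology.

The preimage of the unit section is therefore smooth over $R$, and meets $\mathcal Q_{\mathbf m}$ in a geometrically irreducible variety. Let $R_1$ be its local ring at the generic point of this variety. We obtain a point of $X$ over the fraction field of $R_1$. The field $\kappa$ is algebraically closed in the residue field of $R_1$, so the Galois group of that residue field surjects onto $G$.

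Over the strict henselization of $R_1$, our point is represented by a line bundle $\cM$ on $\cC$ with multidegree $\mathbf m$. If a Galois element maps to $\gamma^i$, with $0\leq i<d$, then the corresponding conjugate of $\cM$ is isomorphic to
$$\cM(D+\gamma D+\dots+\gamma^{i-1}D).$$
On the generic fiber, these isomorphisms give a $2$-cocycle representing $\alpha$. Since $\sum_i\gamma^iD=\mathrm{div}(t)$, its valuation on a pair mapping to $(\gamma^i,\gamma^j)$ is, up to an overall sign, $1$ if $i+j\geq d$ and $0$ otherwise. This cocycle generates $H^2(G,\Z)=\mathrm{Hom}(G,\Q/\Z)$. Hence the residue of $\alpha$ has order $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Suppose that a degeneration birational to $X$ has a Kulikov model $\cX$. The Brauer group is a birational invariant, so $\alpha$ is defined on the generic fiber of $\cX$. It lifts to a class in $H^2(\cX\setminus\cX_0,\Z/r)$ for some $r$.

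By Lemma \ref{lem:unramified}, the residues of this class along all components of $\cX_0$ vanish. So it extends over the complement of the double locus. As $\cX$ is a manifold and the double locus has complex codimension two, it extends over $\cX$.

Therefore $\alpha$ has no residue along any divisor of a regular projective model dominating $\cX$. By purity of the Brauer group, $\alpha$ extends to this model, so it is unramified at all divisorial valuations. By purity again, it extends to a regular projective model of $X$. By the valuative criterion of properness, this contradicts Lemma \ref{lem:ramified}.
\end{proof}

\end{document}
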